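\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\begin{document}

\title[Density bounds and divergence of fluctuations]{Density bounds and divergence of fluctuations for first- and last-passage functionals of a Poisson point measure in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lower bounds are given for the fluctuations of two functionals of a Poisson point measure in $\R^3$: the passage time in Euclidean first-passage percolation, and the length of the longest increasing chain (Ulam's problem in three dimensions). At scale $n$, each functional is shown to fall into any unit interval with probability $O((\log n)^{-1/3})$. In particular, its variance diverges, at least as fast as $(\log n)^{2/3}$. The proofs use \emph{stretching transformations} of the configurations of the point measure.
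\end{abstract}

\maketitle

\section{Introduction}

In this paper, we prove that the fluctuations of an optimal path functional diverge in dimension three, for two standard models built on a Poisson point measure. The first is the Euclidean first-passage percolation of Howard and Newman \cite{HN97,HN01}. The second is the longest increasing chain among random points of a cube \cite{BW,BB}. Whether the variance of a passage time tends to infinity in a dimension greater than two is an old question; see \cite{ADH}, Chapter 3. To our knowledge, no diverging lower bound was known for either of these models in any dimension $d\geq3$. For $d=3$ we obtain the lower bound $c(\log n)^{2/3}$ for both, together with the corresponding bound on the probability of every short interval.

The method comes from A.~Kulik \cite{Kulik}. He proves absolute continuity for poorly differentiable Poisson functionals by moving the points of the configuration with a group of \emph{time stretching transformations} and applying Davydov's \emph{stratification method} \cite{DLS} on its orbits. We use this idea quantitatively, with two kinds of transformations. Suppose the functional has fluctuations of size $\sigma$. Transformations of the first kind straighten a bent path. They show that, at distance $t$ from its origin, the optimal path is typically within $\sqrt{\sigma t}$ of the straight line. Those of the second kind change the density of points in this paraboloid. Informally, they give
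\begin{equation}\label{heur}
\sigma^2\gtrsim\int^n(\sigma t)^{-(d-1)/2}\,dt ,
\end{equation}
which for $d=3$ reads $\sigma^3\gtrsim\log n$.

The second step follows Wehr and Aizenman \cite{WA} and Newman and Piza \cite{NP}. The closest results for our models are those of Howard \cite{Howard} and of Bollob\'as and Janson \cite{BJ}, who obtained polynomial lower bounds in the plane. The available confinement estimates place the path in a tube of width about $t^{3/4}$, and with this width the integral in \eqref{heur} converges when $d=3$. The main new point is therefore the first step (Proposition \ref{pbend} and Lemma \ref{lcorner}), which needs neither a union bound nor a tail estimate at scale $\sigma$. A law-preserving shear was used for a similar purpose by Dembin, Elboim, Hadas and Peled \cite{DEHP}, in a model whose exactly quadratic energy makes the effect of the shear explicit. Our models have no such identity.

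We mention some further related work. For the lattice $\mathbb Z^2$, divergence of fluctuations was proved in \cite{NP,PP}; see \cite{Chat,BC,DHHX,Elboim} for distributional versions. Basu, Sidoravicius and Sly \cite{BSS} proved the scaling relation between fluctuations and wandering for a class of rotation invariant planar models. The planar Ulam problem is exactly solvable \cite{BDJ}. Two auxiliary devices below are borrowed. Differentiating the cost of a path along linear maps of the configuration is due to Bakhtin and Dow \cite{BD}. Pairing two opposite perturbations is the Mermin--Wagner argument in the form of \cite{Pfister}, applied to first-passage percolation in \cite{DEP}.

\section{Basic constructions and the main results}

\subsection{Transformations of configurations.}
Let $\Omega$ be the space of locally finite subsets $\omega\subset\R^d$, and let $P$ be the law of the Poisson point measure of unit intensity. We write $B(x,r)$ for a closed ball, $e_1,\dots,e_d$ for the standard basis, and $|I|$ for the length of an interval $I$.

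A globally Lipschitz vector field $V$ generates a flow $\{\Phi_\theta,\theta\in\R\}$, which acts on $\Omega$ by moving every point of a configuration. We use two standard facts. If $\dv V=0$ almost everywhere, then $\Phi_\theta$ preserves Lebesgue measure, and hence $P$. If $V$ is smooth and compactly supported, then $\Phi_\theta\omega$ is Poisson with intensity $\det D\Phi_{-\theta}$, and hence
\begin{equation}\label{dens}
P(\Phi_\theta\omega\in A)=E\,\1_Ap_\theta,\qquad
p_\theta(\omega)=\exp\Big\{-\sum_{y\in\omega}\int_0^\theta\dv V(\Phi_{-u}y)\,du\Big\}.
\end{equation}

The time stretching transformations of \cite{Kulik} are increasing changes of a single coordinate. We use them in the form
\begin{equation}\label{stretch}
x_i\mapsto\int_0^{x_i}\psi(s)\,ds,\qquad \psi>0,
\end{equation}
with the other coordinates fixed. This map takes a Poisson measure of intensity $\psi(x_i)$ to one of unit intensity, and it preserves the coordinatewise order.

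\subsection{The functionals and the bounds for their distributions.}
Fix $\alpha>1$. A \emph{path} in $\omega$ is a finite sequence $\gamma=(q_0,\dots,q_m)$ of distinct points of $\omega$. Its \emph{edges} are the vectors $q_i-q_{i-1}$, and
$$\cost(\gamma)=\sum_{i=1}^m|q_i-q_{i-1}|^\alpha .$$
Let $q(x)$ be the point of $\omega$ nearest to $x$, with ties broken lexicographically. The \emph{passage time} $T(x,y)$ is the infimum of the costs of paths from $q(x)$ to $q(y)$. Put $T_n=T(0,ne_1)$ for real $n>0$. Then $T(x,y)$ has the law of $T_{|x-y|}$. We need the following known result.

\begin{prop}[\cite{HN97}; \cite{HN01}, Proposition 1.1 and Theorem 2.2]\label{pHN}
Let $d\geq2$ and $\alpha>1$. Almost surely, any two points of $\omega$ are joined by a unique path of minimal cost, called the geodesic. There are $\mu,\kappa,C\in(0,\infty)$ such that
$$P\big(|T_n-\mu n|>n^{2/3}\big)\leq C\exp(-n^\kappa),\qquad n\geq1.$$
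\end{prop}

Below, $c$ and $C$ denote positive constants that depend only on $d$ and $\alpha$. The next two theorems are proved in Sections 3 and 4, respectively.

\begin{thm}\label{t1}
Let $\alpha>1$ and $d\in\{2,3\}$. Put $\sigma_n=(\log n)^{1/3}$ if $d=3$, and $\sigma_n=n^{1/5}$ if $d=2$. The following holds for all large $n$.

1. There is an event $\Omega_n$ with $P(\Omega_n)\geq1-\exp(-n^c)$ such that the measure $P|_{\Omega_n}\circ T_n^{-1}$ is absolutely continuous, with density at most $C/\sigma_n$.

2. For every interval $I$, $P(T_n\in I)\leq C|I|/\sigma_n+\exp(-n^c)$. Moreover, $\Var T_n\geq c\,\sigma_n^2$.
\end{thm}

A finite subset of $\R^3$ is a \emph{chain} if its points can be listed so that all three coordinates increase. For a finite set $S$, let $L(S)$ be the largest size of a chain in $S$. Put $L_n=L(\omega\cap(0,n)^3)$. Put also $\widehat L_N=L(\{X_1,\dots,X_N\})$, where the $X_i$ are independent and uniform in the unit cube. The law of $\widehat L_N$ is that of the length of the longest common subsequence of three independent uniform permutations of $N$ letters.

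\begin{thm}\label{t2}
1. For all large $n$,
$$\max_kP(L_n=k)\leq C(\log n)^{-1/3},\qquad \Var L_n\geq c(\log n)^{2/3}.$$

2. For all large $N$,
$$\max_kP(\widehat L_N=k)\leq C(\log N)^{-1/3},\qquad \Var \widehat L_N\geq c(\log N)^{2/3}.$$
\end{thm}

\section{Stratification and proof of Theorem \ref{t1}}

In this section $n$ is large. All $O(\cdot)$ and $o(\cdot)$ terms refer to $n\to\infty$ and are uniform in every variable except $d$ and $\alpha$.

\subsection{Stratifications generated by flows.}
We begin with a quantitative one-dimensional counterpart of Theorem 2.1 of \cite{Kulik}. Its hypothesis is one-sided, so for a minimum it can be checked on a single competitor.

\begin{lem}\label{lstrat}
Let $f$ be a measurable function on $\Omega$, let $A_0$ be an event, and let $v,\theta_0>0$. Suppose that a flow $\Phi$ satisfies

(i) $f(\Phi_{-\theta}\omega)\leq f(\omega)-v\theta$ for $\omega\in A_0$ and $0\leq\theta\leq2\theta_0$;

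(ii) $P(\Phi_\theta\omega\in A)+P(\Phi_{-\theta}\omega\in A)\geq P(A)$ for all events $A\subset A_0$ and $0\leq\theta\leq\theta_0$.

\noindent Then $P(A_0\cap\{f\in I\})\leq|I|/(v\theta_0)$ for every interval $I$.
\end{lem}

\begin{proof}
Put $A=A_0\cap\{f\in I\}$ and fix $\omega\in\Omega$. Suppose that $\Phi_{\theta'}\omega$ and $\Phi_\theta\omega$ both lie in $A$, where $-\theta_0\leq\theta'<\theta\leq\theta_0$. Condition (i), applied at $\Phi_\theta\omega$, gives $v(\theta-\theta')\leq|I|$. So the set $\{\theta\in[-\theta_0,\theta_0]:\Phi_\theta\omega\in A\}$ has diameter at most $|I|/v$. By (ii) and Fubini's theorem,
\[\theta_0P(A)\leq\int_{-\theta_0}^{\theta_0}P(\Phi_\theta\omega\in A)\,d\theta\leq |I|/v.\qedhere\]
\end{proof}

\subsection{Differential properties of the cost of the geodesic.}
Put $r=n^{1/10}$ and $\delta=r^{-1/6}$. For a path $\beta$, let $s(\beta)=\cost(\beta)/\mu$. Let $\Delta(\beta)$ be its last vertex minus its first one, and let $\Delta_1(\beta)$ be the first coordinate of $\Delta(\beta)$.

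\begin{lem}\label{lblocks}
There is an event $\Omega'_n$ with $P(\Omega_n')\geq1-\exp(-n^c)$ on which the following holds. The points of $\omega$ nearest to $0$ and to $ne_1$ are unique and lie within distance $r$ of these points. The geodesic $\gamma$ joining them lies in $B(0,4n)$. It splits into consecutive subpaths, called blocks, such that every block $\beta$, with first vertex $p$, satisfies

1. $r\leq s(\beta)\leq3r$ and $\beta\subset B(p,6r)$;

2. $\Delta(\beta)=s(\beta)(e_1+O(\delta))$;

3. for every $d\times d$ matrix $M$, with the sum taken over the edges $z$ of $\beta$,
\begin{equation}\label{stress}
S_\beta(M):=\sum_z\alpha|z|^{\alpha-2}\langle z,Mz\rangle=\mu s(\beta)\Big(M_{11}+\frac{\alpha-1}d\tr M+O(\delta\|M\|)\Big).
\end{equation}
\end{lem}

\begin{proof}
Call $\omega$ \emph{regular} if
\begin{equation}\label{reg}
\big|T(p,q)-\mu|p-q|\big|\leq C_0(|p-q|\vee r)^{2/3},\qquad p,q\in\omega\cap B(0,n^2).
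\end{equation}
For a suitable constant $C_0$ this has probability at least $1-\exp(-n^c)$. Indeed, if $|p-q|\leq r^{2/(3\alpha)}$, then \eqref{reg} follows from $0\leq T(p,q)\leq|p-q|^\alpha$. For the other pairs, replace $p,q$ by nearest points $x,y$ of $\mathbb Z^d$. This changes $T$ by a bounded amount, since $|p-q(x)|\leq2|p-x|$. Then apply Proposition \ref{pHN} to the polynomially many pairs $x,y$.

Fix a basis $\mathcal M$ of the space of traceless matrices. Let $\Omega_n'$ be the event that the assertion about the nearest points holds, that geodesics exist and are unique, and that $\omega$ and all the configurations $\exp(\pm\delta M)\omega$, $M\in\mathcal M$, are regular. Each of these configurations has law $P$, so $\Omega'_n$ has the required probability. Fix $\omega\in\Omega_n'$.

We have $\cost(\gamma)\leq2\mu n$, so the edges of $\gamma$ are shorter than $n$. By \eqref{reg}, reaching a first vertex outside $B(0,4n)$ would cost more than $2\mu n$. Thus $\gamma\subset B(0,4n)$. Every subpath $\beta$ of $\gamma$ is a geodesic, so \eqref{reg} gives
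\begin{equation}\label{sub}
|\Delta(\beta)|\leq2(s(\beta)\vee r),\qquad\big||\Delta(\beta)|-s(\beta)\big|\leq C(s(\beta)\vee r)^{2/3}.
\end{equation}
An edge $z$ with $|z|\geq r^{2/3}$ would satisfy $|z|^\alpha\leq C|z|$ by \eqref{reg}, which is impossible for large $n$. So, by \eqref{reg} again, a single edge has $s\leq Cr^{2/3}\leq r$. Cut $\gamma$ each time the current piece reaches $s\geq r$, and attach the remainder to the last piece. This gives statement 1.

Write $v(\beta)=\Delta(\beta)/s(\beta)$. Let $\beta'\subset\beta''$ be subpaths with $s:=s(\beta')\geq r$ and $s(\beta'')\leq3s$, and let $u$ be the unit vector along $\Delta(\beta'')$. The path $\beta''$ consists of $\beta'$ and two other, possibly trivial, parts. By \eqref{sub}, the additive quantity $s(\cdot)-\langle\Delta(\cdot),u\rangle$ is at least $-Cs^{2/3}$ on each part and at most $Cs^{2/3}$ on $\beta''$. Hence $1-\langle v(\beta'),u\rangle\leq Cs^{-1/3}$. Both $|v(\beta')|$ and $|v(\beta'')|$ equal $1+O(s^{-1/3})$, and therefore
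$$|v(\beta')-v(\beta'')|\leq Cs^{-1/6}.$$
Start from a block $\beta$, add edges until $s$ has doubled or $\gamma$ is exhausted, and repeat. Summing the resulting geometric series gives $|v(\beta)-v(\gamma)|\leq C\delta$. Since $v(\gamma)=e_1+O(n^{-1/3})$, statement 2 follows.

For the identity matrix, \eqref{stress} holds with no error term. By linearity it remains to consider $M\in\mathcal M$. Write $\Delta=\Delta(\beta)$. Taylor's formula and the regularity of $\exp(\pm\delta M)\omega$ give
\begin{align*}
\mu s(\beta)\pm\delta S_\beta(M)+C\delta^2r&\geq\cost(\exp(\pm\delta M)\beta)\geq\mu|\exp(\pm\delta M)\Delta|-Cr^{2/3}\\
&\geq\mu|\Delta|\pm\delta\mu\frac{\langle\Delta,M\Delta\rangle}{|\Delta|}-C\delta^2r-Cr^{2/3}.
\end{align*}
Use both signs, \eqref{sub}, and the identity $r^{2/3}=\delta^2r$. We get $S_\beta(M)=\mu\langle\Delta,M\Delta\rangle/|\Delta|+O(\delta r)$. Together with statement 2, this proves \eqref{stress}.
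\end{proof}

On $\Omega'_n$ the endpoints of the blocks have increasing first coordinates. The broken line through them is the graph of a function $t\mapsto g(t)=(g_2(t),\dots,g_d(t))$, which we extend to $\R$ by constants. By Lemma \ref{lblocks},
\begin{equation}\label{lip}
|g(t)-g(t')|\leq C\delta|t-t'|,\qquad|g(0)|\leq2r.
\end{equation}

\begin{lem}\label{lmove}
Let $\omega\in\Omega_n'$, let $\beta$ be a block with first vertex $p$, and let $\Phi$ be the flow of a Lipschitz field $V$. Suppose that $V$ is $C^1$ near the set $\{\Phi_ux:x\in B(p,6r),\,|u|\leq|\theta|\}$. Suppose that on this set $\|DV\|\leq b$ and $\|DV-DV(p)\|\leq a$, where $|\theta|b\leq1$. Then
$$\cost(\Phi_\theta\beta)-\cost(\beta)=\theta\mu\Delta_1(\beta)\Big(\partial_1V_1(p)+\frac{\alpha-1}d\dv V(p)+O(a+\delta b+|\theta|b^2)\Big).$$
\end{lem}

\begin{proof}
The equation $\frac d{du}D\Phi_u=DV(\Phi_u)D\Phi_u$ shows that on $B(p,6r)$
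$$D\Phi_\theta-\mathrm{Id}=\theta DV(p)+O(|\theta|a+\theta^2b^2),\qquad \|D\Phi_\theta-\mathrm{Id}\|\leq C|\theta|b.$$
An edge $z$ is mapped to $z+Nz$, where $N$ is the average of $D\Phi_\theta-\mathrm{Id}$ over the corresponding segment. For bounded $N$,
$$|z+Nz|^\alpha=|z|^\alpha+\alpha|z|^{\alpha-2}\langle z,Nz\rangle+O(\|N\|^2|z|^\alpha).$$
Sum over the edges and apply statements 2 and 3 of Lemma \ref{lblocks}.
\end{proof}

\subsection{The bending flow.}
Put $J=[\sqrt n,n/2]$.

\begin{prop}\label{pbend}
For $t\in J$, $Y\geq n^{1/5}$ and every interval $I$,
$$P\big(\Omega_n'\cap\{|g(t)|\geq2Y\}\cap\{T_n\in I\}\big)\leq C|I|\,t/Y^2.$$
\end{prop}

\begin{proof}
If $|g(t)|\geq2Y$, then one of the numbers $\pm g_i(t)$ is at least $Y$. The argument is the same in each case, so we consider $A_0=\Omega_n'\cap\{g_2(t)\geq Y\}$.

Write $y=(y_1,y_2)=(x_1-t,x_2)$. Fix a smooth function $\chi$ on $\R^2\setminus\{0\}$, homogeneous of degree zero, which equals $1$ on the \emph{left wedge} $\{y_1\leq-|y_2|\}$ and $0$ on the \emph{right wedge} $\{y_1\geq|y_2|\}$. Put
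$$\Psi=y_1+\frac{|y|^2}2\Big(\frac{\chi(y)}t-\frac{1-\chi(y)}{n-t}\Big),\qquad V=-(\partial_2\Psi)e_1+(\partial_1\Psi)e_2.$$
The field $V-e_2$ depends only on $y$ and is homogeneous of degree one. For $y\neq0$,
\begin{equation}\label{Vb}
\dv V=0,\qquad|V|\leq1+\frac{C|y|}t,\qquad\|DV\|\leq\frac Ct,\qquad\|D^2V\|\leq\frac C{t|y|}.
\end{equation}
So $V$ is Lipschitz and its flow $\Phi$ preserves $P$. On the left and right wedges, respectively,
\begin{equation}\label{rot}
V=\frac{-x_2e_1+x_1e_2}t,\qquad V=\frac{x_2e_1+(n-x_1)e_2}{n-t}.
\end{equation}
These fields generate rotations that fix $0$ and $ne_1$, respectively. In particular, $\Phi$ rotates the balls $B(0,t/2)$ and $B(ne_1,t/2)$ onto themselves. For $\omega\in\Omega'_n$, the path $\Phi_{-\theta}\gamma$ therefore joins the points of $\Phi_{-\theta}\omega$ nearest to $0$ and $ne_1$, and
\begin{equation}\label{comp}
T_n(\Phi_{-\theta}\omega)\leq\cost(\Phi_{-\theta}\gamma).
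\end{equation}

Let $\omega\in A_0$ and $H=g_2(t)$. Then $r=o(H)$, and $H=o(t)$ by \eqref{lip}. Let $0\leq\theta\leq c_0Y$, where the small constant $c_0$ is chosen below. The other constants do not depend on $c_0$. Consider a block with first vertex $p$.

Suppose $|p_1-t|\geq3H$. By \eqref{lip}, $|p_2|\leq|p_1-t|/2$, so $B(p,H)$ lies in one of the wedges. By \eqref{rot}, $|V|\leq C$ on this ball: we have $|p|\leq2t$ in the left wedge and $|p|\leq4n$ in the right one. For small $c_0$ the block stays in the ball. It therefore moves rigidly, and its cost does not change.

Suppose $|p_1-t|<3H$. Then $|p_2-H|\leq C\delta H$, so $H/3\leq|y|\leq5H$ on $B(p,H/2)$. By \eqref{Vb}, for small $c_0$ the points of $B(p,6r)$ move by at most $C\theta$ and stay in $B(p,H/2)$. Lemma \ref{lmove} applies with $b=C/t$ and $a=C(r+\theta)/(tH)$. For these values
$$a+\delta b+\theta b^2\leq(Cc_0+o(1))/t.$$
The segments joining the endpoints of these blocks project onto intervals of the first axis that tile $[t-3H,t+3H]$, up to $O(r)$ at each end. For $u$ in such an interval, \eqref{Vb} gives $\partial_1V_1(p)=\partial_1V_1(ue_1+He_2)+o(1/t)$.

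Summing over all blocks, we obtain
$$\cost(\Phi_{-\theta}\gamma)-\cost(\gamma)\leq-\theta\mu\Big(\int_{t-3H}^{t+3H}\partial_1V_1(ue_1+He_2)\,du-(Cc_0+o(1))\frac Ht\Big).$$
By \eqref{rot}, the integral equals $H/(n-t)+H/t$. For small $c_0$, \eqref{comp} now gives
$$T_n(\Phi_{-\theta}\omega)\leq T_n(\omega)-\theta\mu Y/(2t).$$
Apply Lemma \ref{lstrat} with $v=\mu Y/(2t)$ and $\theta_0=c_0Y/2$.
\end{proof}

\subsection{The squeezing flow and proof of Theorem \ref{t1}.}
Put
$$\eps(t)=t^{-(d-1)/2},\qquad G=\int_J\eps(t)\,dt,\qquad K=G^{1/(d+3)},\qquad w(t)=K\sqrt t.$$
The number $G$ is of order $\log n$ for $d=3$ and of order $\sqrt n$ for $d=2$. In both cases $K^2$ is of order $\sigma_n$. On $J$ we have $n^{1/4}\leq w(t)\leq t$ and $\eps(t)\leq n^{-1/4}$.

Write $x=(x_1,x')$ and put
$$U=\{x:x_1\in J,\ |x'|\leq2w(x_1)\},\qquad Z=\sum_{x\in\omega\cap U}\eps(x_1)^2.$$
Then $EZ$ is a constant multiple of $K^{d-1}G$, and $EZ\geq1$. Each term of $Z$ is at most $n^{-1/2}$, so $Ee^{\sqrt nZ}\leq e^{2\sqrt nEZ}$ and $P(Z>3EZ)\leq e^{-\sqrt n}$. Thus the event
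$$\Omega_n=\Omega_n'\cap\{Z\leq3EZ\}$$
has the probability required in the theorem. On this event, put
$$R=\int_J\eps(t)\1_{\{|g(t)|>w(t)\}}\,dt.$$

\begin{prop}\label{psq}
There is $c_1>0$ such that, for every interval $I$,
$$P\big(\Omega_n\cap\{R\leq c_1G\}\cap\{T_n\in I\}\big)\leq C|I|\,K^{(d-1)/2}G^{-1/2}.$$
\end{prop}

\begin{proof}
Take a smooth function $\zeta:\R\to[0,1]$ that is supported in $J$, equals $1$ on $[2\sqrt n,n/4]$, and satisfies $|\zeta^{(j)}(t)|\leq Ct^{-j}$ on $J$ for $j=1,2$. Then $\int_J\zeta\eps\,dt\geq G/2$. Fix a smooth function $\varphi$ on $\R^{d-1}$ that equals $1$ on the unit ball and vanishes outside the ball of radius $2$. Let $\Phi$ now be the flow of
$$V(x)=\zeta(x_1)\,\eps(x_1)\,\varphi\big(x'/w(x_1)\big)\,(0,x').$$
This field is supported in $U$, and its flow preserves $x_1$. Since $w(t)\leq t$ on $J$,
\begin{equation}\label{Vs}
|V|\leq C\eps w,\qquad\|DV\|\leq C\eps,\qquad\|D^2V\|\leq C\eps/w,
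\end{equation}
where $\eps$ and $w$ are evaluated at $x_1$. The field vanishes on $B(0,2r)$ and $B(ne_1,2r)$, so \eqref{comp} holds for this flow as well.

Let $0\leq\theta\leq1$. A block with first vertex $p$ can move only if $p_1$ is within $6r$ of $J$. For such a block, Lemma \ref{lmove} applies with $b=C\eps$ and $a=C\eps(r+\eps w)/w$, evaluated at $p_1$. Here $a+\delta b+\theta b^2=o(\eps(p_1))$. The oscillation of $\dv V$ on $B(p,6r)$ is also $o(\eps(p_1))$. Since $V_1=0$, summing over the blocks gives
$$\cost(\Phi_{-\theta}\gamma)-\cost(\gamma)=-\theta\mu\frac{\alpha-1}d\Big(\int_J\dv V(t,g(t))\,dt+o(G)\Big).$$
The integrand equals $(d-1)\zeta(t)\eps(t)$ when $|g(t)|\leq w(t)$, and it is always at least $-C\eps(t)$. So the integral is at least $G/2-CR$. This is at least $G/4$ if $R\leq c_1G$ and $c_1$ is small. Hence condition (i) of Lemma \ref{lstrat} holds on $A_0=\Omega_n\cap\{R\leq c_1G\}$, with $v=cG$ and any $\theta_0\leq1/2$.

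By \eqref{Vs}, $|\dv V(\Phi_ux)-\dv V(\Phi_{-u}x)|\leq C|u|\eps(x_1)^2$ for $x\in U$, and the left side vanishes for $x\notin U$. So \eqref{dens} gives $p_\theta p_{-\theta}\geq\exp(-C\theta^2Z)$. Take $\theta_0=c(K^{d-1}G)^{-1/2}$ with $c$ small. On $\Omega_n$, for $0\leq\theta\leq\theta_0$,
$$p_\theta+p_{-\theta}\geq2\sqrt{p_\theta p_{-\theta}}\geq1.$$
This gives condition (ii), and Lemma \ref{lstrat} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
By Markov's inequality and Proposition \ref{pbend} with $Y=w(t)/2$,
$$P\big(\Omega_n\cap\{R>c_1G\}\cap\{T_n\in I\}\big)\leq\frac1{c_1G}\int_J\eps(t)\frac{C|I|\,t}{w(t)^2}\,dt\leq\frac{C|I|}{K^2}.$$
By the choice of $K$, the bound in Proposition \ref{psq} is also $C|I|/K^2$. Thus $P(\Omega_n\cap\{T_n\in I\})\leq C|I|/\sigma_n$ for every interval $I$. This proves statement 1 and the first bound in statement 2. That bound gives $P(|T_n-ET_n|>c\sigma_n)\geq1/2$ for small $c$, and the variance bound follows.
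\end{proof}

\section{Time stretching for the longest chain and proof of Theorem \ref{t2}}

The length of the longest chain is constant along the orbits of the transformations \eqref{stretch}. The integration-by-parts formula associated with them therefore yields exact identities, and we use these in place of Lemma \ref{lstrat}.

\subsection{Pivotal points.}
Fix $n\geq2$ and an integer $k\geq0$, and put $Q=(0,n)^3$. For a Borel set $D\subset Q$, put
$$F(D)=P(L(\omega\cap D)>k),\qquad\pi_D(x)=\1_D(x)\,P\big(L(\omega\cap D)\leq k<L((\omega\cap D)\cup\{x\})\big).$$
Write $\pi=\pi_Q$. This function is symmetric in the three coordinates. By the $i$-th \emph{marginal} of a function on $Q$ we mean its integral over the two coordinates other than $x_i$.

For a bounded measurable function $h$ on $Q$, let $P_{\theta h}$ be the Poisson law on $Q$ with intensity $1+\theta h$. Its density with respect to the law of unit intensity is $e^{-\theta\int h}\prod_{x\in\omega\cap Q}(1+\theta h(x))$. Differentiating, and then using the Mecke formula (\cite{LP}, Theorem 4.1), we get
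\begin{equation}\label{ibp}
\frac d{d\theta}\Big|_{\theta=0}P_{\theta h}(L(\omega\cap D)>k)=E\,\1_{\{L(\omega\cap D)>k\}}\Big(\sum_{x\in\omega\cap Q}h(x)-\int_Qh\Big)=\int_Qh\,\pi_D .
\end{equation}

\begin{lem}\label{lpiv}
1. $\int_Q\pi^2\leq1/4$.

2. The first marginal of $\pi$ is almost everywhere equal to a constant $\rho=\rho(n,k)$, and $\frac d{dn}P(L_n>k)=3\rho$.
\end{lem}

\begin{proof}
The middle term of \eqref{ibp} is the covariance of an indicator and a variable with variance $\int h^2$. So it is at most $\frac12(\int h^2)^{1/2}$. Taking $h=\pi$ gives statement 1.

Let $h=h(x_1)$ with $\int_0^nh=0$. For small $\theta$, the map \eqref{stretch} with $\psi=1+\theta h$ preserves $Q$ and the order. Hence the probability in \eqref{ibp}, with $D=Q$, does not depend on $\theta$, and $\int h\pi=0$. So the first marginal is a constant $\rho$, and $\int\pi=n\rho$.

The function $n\mapsto P(L_n>k)$ is smooth, being a Poisson mixture. By scaling, replacing $n$ by $(1+\theta)n$ is the same as multiplying the intensity by $(1+\theta)^3$. Thus $n\frac d{dn}P(L_n>k)=3\int\pi$ by \eqref{ibp}.
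\end{proof}

The next lemma plays the role of Proposition \ref{pbend}.

\begin{lem}\label{lcorner}
For almost every $t\in(0,n)$ and every $Y\in(0,t]$,
$$\iint_{|x_2-t|>Y}\pi(t,x_2,x_3)\,dx_2\,dx_3\leq\frac{12\,t}{Y^2}.$$
\end{lem}

\begin{proof}
For $z=(z_1,z_2)$ with $0<z_2<z_1<n$, put
$$D_z=Q\setminus\{x_1<z_1,\ x_2>z_2\},\qquad S_z=Q\cap\{x_1>z_1,\ x_2<z_2\}.$$
No point of $S_z$ is comparable with a point of $Q\setminus D_z$. So every chain in $Q$ through a point of $S_z$ lies in $D_z$, and
\begin{equation}\label{dom}
\pi\leq\pi_{D_z}\quad\text{on }S_z.
\end{equation}

A stretching of $x_i$ that fixes $0$, $z_i$ and $n$ preserves $D_z$, for $i=1,2$. As in Lemma \ref{lpiv}, it follows that the first marginal of $\pi_{D_z}$ equals a constant $u_-$ on $(0,z_1)$ and a constant $u_+$ on $(z_1,n)$, almost everywhere. Likewise, its second marginal equals $v_-$ on $(0,z_2)$ and $v_+$ on $(z_2,n)$. These four numbers are nonnegative and depend on $z$.

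Up to a null set, $D_z$ is a union of three boxes. By piecewise linear stretching, the law of $L(\omega\cap D_z)$, given the numbers of points in these boxes, does not depend on $z$. Hence $F(z):=F(D_z)$ is a smooth function of $z$. By the same stretching, replacing $z_1$ by $z_1+\theta$ is the same as keeping $D_z$ and using the intensity $1+\theta h$, where
$$h=z_1^{-1}\1_{\{x_1<z_1\}}-(n-z_1)^{-1}\1_{\{x_1>z_1\}}.$$
The same applies to $z_2$. So \eqref{ibp} gives
$$\partial_1F=u_--u_+,\qquad\partial_2F=v_--v_+.$$

We have three inequalities. The set $D_z$ increases with $z_2$, so $v_-\geq v_+$. In $D_z$, $x_1<z_1$ implies $x_2\leq z_2$, so $z_1u_-\leq z_2v_-$. In $D_z$, $x_2>z_2$ implies $x_1\geq z_1$, so $(n-z_2)v_+\leq(n-z_1)u_+$, and hence $v_+\leq u_+$. Therefore
\begin{equation}\label{diffineq}
\begin{split}
\partial_2F-\partial_1F=(v_--u_-)+(u_+-v_+)&\geq\Big(1-\frac{z_2}{z_1}\Big)(v_-+u_+-v_+)\\
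&\geq\Big(1-\frac{z_2}{z_1}\Big)\max(u_+,v_-).
\end{split}
\end{equation}

Now fix $z$. Let $\Lambda$ be the larger of the essential suprema of the first and second marginals of $\pi\1_{S_z}$. Put $m=(z_1+z_2)/2$, $y_0=(z_1-z_2)/2$, and $z(y)=(m+y,m-y)$ for $0<y\leq y_0$. Since $S_z\subset S_{z(y)}$, \eqref{dom} shows that $\Lambda$ is at most the value of $\max(u_+,v_-)$ at $z(y)$. By \eqref{diffineq},
$$-\frac d{dy}F(z(y))\geq\frac{2y}{z_1}\Lambda.$$
Integrating over $(0,y_0)$ and using $0\leq F\leq1$, we obtain
\begin{equation}\label{Lam}
\Lambda\leq\frac{4z_1}{(z_1-z_2)^2}.
\end{equation}

For almost every $t$, both marginals of $\pi\1_{S_z}$ at $t$ obey the bound \eqref{Lam} for all rational $z$ at once. Use the first marginal and let $z_1\uparrow t$, $z_2\uparrow t-Y$. This bounds the integral over $\{x_2<t-Y\}$ by $4t/Y^2$. Use the second marginal and let $z_2\downarrow t$, $z_1\downarrow t+Y$. By the symmetry of $\pi$, this bounds the integral over $\{x_2>t+Y\}$ by $4(t+Y)/Y^2\leq8t/Y^2$. If $Y=t$ or $t+Y\geq n$, the respective integral is zero.
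\end{proof}

\subsection{Proof of Theorem \ref{t2}.}
Suppose that $\rho\geq48/\sqrt n$. For $t\in(\sqrt n,n)$ put $Y=(48t/\rho)^{1/2}$, so that $Y\leq t$. Apply Lemma \ref{lcorner} to $x_2$ and, by symmetry, to $x_3$. For almost every $t$, the function $\pi(t,\cdot,\cdot)$ has total integral $\rho$, and its integral outside the square $[t-Y,t+Y]^2$ is at most $24t/Y^2=\rho/2$. By the Cauchy--Schwarz inequality on this square,
$$\iint\pi(t,x_2,x_3)^2\,dx_2\,dx_3\geq\frac{(\rho/2)^2}{4Y^2}=\frac{\rho^3}{768\,t}.$$
Integrate over $t\in(\sqrt n,n)$. Statement 1 of Lemma \ref{lpiv} gives $\rho^3\log n\leq384$. Taking into account the case $\rho<48/\sqrt n$, we conclude that
\begin{equation}\label{hit}
\frac d{dn}P(L_n>k)\leq C(\log n)^{-1/3},\qquad n\geq2,\ k\geq0.
\end{equation}

If $L_n=k$ and the cube $(n,n+1)^3$ contains a point of $\omega$, then $L_{n+1}>k$. The two conditions are independent, so
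$$(1-e^{-1})P(L_n=k)\leq P(L_{n+1}>k)-P(L_n>k).$$
Together with \eqref{hit}, this gives the first bound of statement 1.

For statement 2, counting chains gives $P(\widehat L_m\geq j)\leq m^j/(j!)^3$, and hence $E\widehat L_m\leq Cm^{1/3}$. If $\widehat L_m\neq\widehat L_{m-1}$, then $X_m$ belongs to every longest chain in $\{X_1,\dots,X_m\}$. At most $\widehat L_m$ points have this property. By exchangeability,
$$P(\widehat L_m\neq\widehat L_{m-1})\leq E\widehat L_m/m\leq Cm^{-2/3}.$$
Let $N'$ be a Poisson variable with mean $N$, independent of the $X_i$. Then $\widehat L_{N'}$ has the law of $L_{N^{1/3}}$, and
$$P(\widehat L_{N'}\neq\widehat L_N)\leq P(N'<N/2)+CN^{-2/3}E|N'-N|\leq CN^{-1/6}.$$
This gives the first bound of statement 2.

Finally, if all atoms of an integer-valued variable are at most $p\leq1/4$, then it lies within $1/(8p)$ of its mean with probability at most $1/2$. Both variance bounds follow. \qed

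\subsection{A discussion on the range of the method.}
The bounds are not expected to be sharp, since fluctuations in dimension three are believed to grow like a power of $n$. For $d\geq4$ the integral in \eqref{heur} converges, and the argument gives no divergence. The proofs also rely on moving the points of the configuration continuously, so they do not settle the question for the lattice $\mathbb Z^3$.

The planar exponent $1/5$ in Theorem \ref{t1} is the one obtained by combining the inequality of \cite{WA} with the scaling relation studied in \cite{BSS}. We included the case $d=2$ because the same proof gives this exponent in the form of a density bound.

The condition $\alpha>1$ cannot be dropped. For $\alpha=1$ the divergence term in Lemma \ref{lmove} vanishes, and $T_n=|q(0)-q(ne_1)|$ has bounded variance.

\end{document}
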